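# Interpolation and local growth in Hardy spaces of Dirichlet series

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every bounded classical interpolating sequence in $\operatorname{Re}s>1/2$ is interpolating for the Hardy space $\mathcal H^p$ of Dirichlet series if and only if $p\le2$. This answers a question of Saksman and Seip and of Bondarenko, Brevig, Saksman and Seip. We also show that for $p<2$ the logarithm of the best local embedding constant for Dirichlet polynomials of length $N$ has order $(\log\log N)^{1/3}$. This gives the sharp substitute for the Blaschke condition.

## 1. Problems and results

The letter $q$ always denotes a prime. The Bohr lift $\mathcal Bf$ of a Dirichlet series $f$ is obtained by replacing each $q^{-s}$ by a variable $\omega_q$. For $0<p<\infty$, the space $\mathcal H^p$ is the completion of the Dirichlet polynomials in $\|f\|_p=\|\mathcal Bf\|_{L^p(\mathbb T^\infty)}$. Its elements are holomorphic in $\operatorname{Re}s>1/2$. We write $H^p$ for the classical Hardy space of that half-plane.

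### Interpolation

Let $S$ be a sequence of distinct points $s_j=\frac12+\delta_j+it_j$ with $\delta_j>0$. Let $\ell^p_S$ be the space of sequences with $\sum\delta_j|a_j|^p<\infty$. We compare two classes of bounded sequences:

- $S\in\mathcal I_p$ if for every $a\in\ell^p_S$ there is $f\in\mathcal H^p$ with $f(s_j)=a_j$ for all $j$.
- $S\in\mathcal I$ if $S$ is hyperbolically separated and the masses $\delta_j$ at $s_j$ form a Carleson measure.

For $1\le p<\infty$, the Shapiro–Shields theorem [ShS] says that a bounded $S$ satisfies $\ell^p_S\subset H^p|_S$ exactly when $S\in\mathcal I$. In that case restriction maps $H^p$ boundedly onto $\ell^p_S$.

Olsen and Seip [OSe] proved $\mathcal I_2=\mathcal I$. Taking roots of the data gives $\mathcal I\subset\mathcal I_{2/n}$ for integers $n\ge1$. Whether this extends to other exponents is asked in [SS, §2]. In [BBSS, §2.4] it is recorded as unknown for every $p$ not of the form $2/n$.

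**Theorem A.**

1. If $0<p<2$, then $\mathcal I\subset\mathcal I_p$.
2. If $0<p<2$, then $\mathcal I_p$ contains a sequence with $\sum\delta_j=\infty$. Hence $\mathcal I_p\ne\mathcal I$.
3. If $2<p<\infty$, then $\mathcal I_p\subsetneq\mathcal I$. Moreover, every $S\in\mathcal I_p$ satisfies
$$\sum_j\delta_j^{\theta}<\infty\quad\text{for all }\theta>\theta_p:=\frac{\log(p/2)}{p/2-1},$$
and $\theta_p<1$.

### Local embedding

Let $\Lambda_p(N)$ be the best constant in
$$\int_0^1|f(\tfrac12+it)|^p\,dt\le\Lambda_p(N)\|f\|_p^p,\qquad f(s)=\sum_{n\le N}a_nn^{-s}.$$
It is bounded for $p=2$ [HLS], and Chen, Fang, Guo, Hou, Shao and Zhou [C+] recently proved boundedness for all $p>2$. For $p<2$, Harper's theorem [H] gives $\Lambda_p(N)\gtrsim(\log\log N)^{p/4}$. The upper bounds I know of in this range are powers of $\log N$, coming from Helson-type inequalities (see [BB, BBSS]).

**Theorem B.** Let $0<p<2$. There are $c_p>0$ and an absolute constant $C$ such that, for large $N$,
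$$\exp\big(c_p(\log\log N)^{1/3}\big)\le\Lambda_p(N)\le\exp\big(C(\log\log N)^{1/3}\big).$$
For small $\delta>0$, the same bounds with $1/\delta$ in place of $\log N$ hold for
$$\sup_{\|f\|_p\le1}\int_0^1|f(\tfrac12+\delta+it)|^p\,dt.$$

In particular, $\mathcal H^p$ embeds locally in the Bergman space with exponent $p$ and weight $(\operatorname{Re}s-\frac12)^\alpha$ for every $\alpha>-1$.

Problems 2.3 and 2.4 of [SS] ask whether, for $p<2$, functions in $\mathcal H^p$ satisfy the Blaschke condition and lie locally in the Nevanlinna class. Allu and Mondal [AM] answered the second negatively, using Harper's theorem. We find the exact order of failure in both.

**Corollary C.** Let $0<p<2$ and $R\ge3$. For $0\ne f\in\mathcal H^p$, both
$$\int_{-R}^R\log^+|f(\tfrac12+\delta+it)|\,dt\qquad\text{and}\qquad\sum_{\substack{f(1/2+z)=0\\ |z|\le R,\ \operatorname{Re}z>\delta}}\operatorname{Re}z$$
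are $O((\log\frac1\delta)^{1/3})$ as $\delta\to0$. For some $f$, neither is $o((\log\frac1\delta)^{1/3})$.

I do not characterize $\mathcal I_p$ geometrically for $p\ne2$, and I do not claim that $\theta_p$, $c_p$ or $C$ is optimal.

### Method and credits

Like Defant and Pérez [DP], we assemble the translates of a scalar Dirichlet series into one vector-valued series, estimate that series, and return to scalars. Here the vector consists of vertical translates of Euler products, measured in $\ell^2$ or in iterated $\ell^r$ norms. We return to scalars using random signs or unused primes. The obstruction for $p>2$ comes from the reverse passage, from scalar interpolants to an $\ell^2$-valued series.

As in [DP, §4], our upper bound dominates evaluation by a positive kernel, so it holds for coefficients in any Banach space. Localizing such a kernel to a rotation-invariant set in Möbius coordinates is due to Perfekt [P].

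Proposition 1 is an $H^p$ counterpart of a theorem of Olsen and Saksman [OSa] for $p=2$. Its proof uses the standard stopping time from atomic decompositions, and martingales ordered by the primes as in [H, C+]. Lemma 3 was suggested by the slowdown of branching Brownian motion with decreasing variance [FZ].

## 2. Preliminaries

From now on we use the variable $w=s-\frac12$ and write $f(w)$. Thus $q^{-w}/q$ has lift $q^{-1/2}\omega_q$. The symbol $\mathbb E$ denotes integration over $\mathbb T^\infty$, and inside it we identify a series with its lift. Implicit constants may depend on $p$ and $R$.

We use the Cole–Gamelin estimate [CG]:
$$|\mathcal Bf(z)|^p\le\|f\|_p^p\prod_q(1-|z_q|^2)^{-1},\qquad z\in\ell^2\cap\mathbb D^\infty.\tag{1}$$
The prime number theorem gives
$$\sum_{q\le e^u}\frac{\log q}q=u+c+O(u^{-2}),\qquad u\ge1.\tag{2}$$
By partial summation, $\sum_{q\le x}1/q=\log\log x+O(1)$, and
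$$\sum_{y<q\le x}\frac{\cos(h\log q)}q=O(1)\qquad(0<h\le1,\ \log y\ge1/h).\tag{3}$$

For $0\le b_q\le2/p$, with $b_q=0$ when $q>x$, put
$$\mathcal E_b(w)=\exp\Big(\sum_qb_q\frac{q^{-w}-1}q\Big).$$
Then $\mathcal E_b(0)=1$, and for $\operatorname{Re}w\ge0$,
$$e^{-C_p|w|\log x}\le|\mathcal E_b(w)|\le1,\qquad|\mathcal E_b'(w)|\lesssim\log x.\tag{4}$$
Since $\mathbb Ee^{2u\operatorname{Re}\omega_q}=\sum_n u^{2n}/n!^2\le e^{u^2}$, for any finite set $\mathcal P$ of primes we have
$$\mathbb E|\mathcal E_b|^r\le\exp\Big(-\sum_{q\in\mathcal P}\frac1q\Big)\qquad\text{when }b=\tfrac2r\mathbf 1_{\mathcal P}.\tag{5}$$

Fix a smooth $\chi\ge0$, compactly supported in $(\frac14,4)$ and equal to $1$ on $[\frac12,2]$. Define
$$V_k(w)=\frac1{2\pi}\int\chi(2^{-k}\xi)e^{-\xi w}d\xi,\qquad\widetilde V_k(w)=\frac1{2\pi}\sum_q\frac{\log q}q\chi(2^{-k}\log q)q^{-w}.$$
For $\operatorname{Re}w\ge0$, integration by parts and (2) give
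$$|V_k(w)|+2^{-k}|V_k'(w)|\lesssim2^k(1+2^k|w|)^{-4},\tag{6}$$
$$|\widetilde V_k(w)-V_k(w)|\lesssim2^{-k}(1+|w|)\qquad(k\ge2).\tag{7}$$

Finally, $\mathcal I_{np}\subset\mathcal I_p$ for every integer $n\ge1$: interpolate $n$th roots of the data and take the $n$th power.

## 3. Interpolation below 2

**Proposition 1.** Let $1<p\le2$, $R\in\mathbb N$ and $\Omega=\{\operatorname{Re}w>0,\ |w|\le R\}$. For every $g\in H^p$ there is $f\in\mathcal H^p$ with
$$\|f\|_p+\sup_\Omega|f-g|\lesssim\|g\|_{H^p}.$$

*Proof.* Laplace transforms of functions in $C_c^\infty(0,\infty)$ are dense in $H^p$. By approximation and iteration, it suffices to write each such $g$ of norm $1$ as $g=f+e+r$ on $\Omega$, where
$$\|f\|_p+\sup_\Omega|r|\lesssim1,\qquad\|e\|_{H^p}\le\tfrac14.$$
Let $d\ge3$ be an integer, to be fixed at the end. Until then, implicit constants do not depend on $d$.

*Step 1: stopping time.* Write $g=\sum g_k$, where $g_k=\Delta_kg$ and $\Delta_k$ is a smooth Littlewood–Paley multiplier supported in $2^{k-1}\le\xi\le2^{k+1}$. The sum is finite, and
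$$g_k(w)=\int_{\mathbb R}g_k(it)V_k(w-it)\,dt.\tag{8}$$
Consider the dyadic intervals $J\subset[-2R,2R]$ of length $2^{-k}$, $k\ge d$. Put $\lambda_J=\sup_{t\in J}|g_k(it)|$ and discard those with $\lambda_J=0$.

By (6) and (8), $\lambda_J\lesssim\inf_JMg_k$, where $M$ is the Hardy–Littlewood maximal operator on the boundary line. The Littlewood–Paley and Fefferman–Stein inequalities show that $G=(\sum\lambda_J^2\mathbf 1_J)^{1/2}$ satisfies $\|G\|_{L^p}\lesssim1$.

Let $O_n=\{G>2^n\}$. The *rank* of $J$ is the largest $n$ with $|J\cap O_n|>|J|/2$. The *top* $I(J)$ is the largest interval of our family that contains $J$ and has the same rank. Tops of rank $n$ are disjoint, so their total length is at most $2|O_n|$. For such a top $I$,
$$\sum_{I(J)=I}\lambda_J^2|J|\le2\int_{I\setminus O_{n+1}}G^2\le8\cdot4^n|I|.$$
Summing over all tops gives
$$\sum_I|I|\Big(\sum_{I(J)=I}\lambda_J^2\frac{|J|}{|I|}\Big)^{p/2}\lesssim\sum_n2^{np}|O_n|\lesssim1.\tag{9}$$

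*Step 2: construction of $f$.* Put $x_k=\exp(2^{k-d})$. Let $|J|=2^{-k}$, and let $I=I(J)$ have length $2^{-l}$ and left endpoint $t_I$. For $t\in J$ define $A_{J,t}=B_IC_{J,t}$, where
$$B_I(w)=\mathcal E_b(w-it_I),\quad b=\tfrac2p\mathbf 1_{q\le x_l},\qquad C_{J,t}(w)=\mathcal E_{b'}(w-it),\quad b'=\mathbf 1_{x_l<q\le x_k}.$$
By (5),
$$\mathbb E|B_I|^p\lesssim2^d|I|,\qquad\mathbb E|C_{J,t}|^2\lesssim|J|/|I|.\tag{10}$$
Set $f=\sum_{k\ge d}f_k$, where
$$f_k(w)=\sum_{|J|=2^{-k}}\int_Jg_k(it)A_{J,t}(w)\widetilde V_k(w-it)\,dt.$$

For $h\in L^2[-2R,2R]$ let $\hat h(\xi)=\int h(t)e^{i\xi t}dt$. By (2), Sobolev's inequality and Plancherel's theorem,
$$\sum_q\frac{\log q}q|\hat h(\log q)|^2\lesssim\sum_{n\ge0}\sup_{[n,n+1]}|\hat h|^2\lesssim\int|h|^2.\tag{11}$$

Let $\mathcal F_k$ be generated by the $\omega_q$ with $\log q\le2^{k+2}$. The lift of $A_{J,t}$ is $\mathcal F_{k-4}$-measurable. The lift of $\widetilde V_k$ is linear in the variables with $2^{k-2}<\log q<2^{k+2}$. So the $f_k$ are martingale differences along each residue class modulo $4$. By (11),
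$$\mathbb E(|f_k|^2\mid\mathcal F_{k-4})\lesssim\sum_{|J|=2^{-k}}\frac{\lambda_J^2}{|J|}\int_J|A_{J,t}|^2dt.$$

For $p\le2$, the Burkholder–Gundy inequality bounds the $L^p$ norm of a martingale by that of its conditional square function. Hence
$$\|f\|_p^p\lesssim\mathbb E\Big(\sum_I|B_I|^2X_I\Big)^{p/2},\qquad X_I=\sum_{I(J)=I}\frac{\lambda_J^2}{|J|}\int_J|C_{J,t}|^2dt.$$
The variables $B_I$ and $X_I$ are independent. Subadditivity and concavity of $u^{p/2}$, followed by (10) and (9), give
$$\|f\|_p^p\lesssim\sum_I\mathbb E|B_I|^p\,(\mathbb EX_I)^{p/2}\lesssim2^d.$$

*Step 3: the error.* Put
$$e_k(w)=\sum_{|J|=2^{-k}}\int_Jg_k(it)\big(1-A_{J,t}(w)\big)V_k(w-it)\,dt,\qquad e=\sum_{k\ge d}e_k.$$
By (8), the difference $g_k-f_k-e_k$ consists of an integral against $V_k-\widetilde V_k$ over $|t|\le2R$, and the part of (8) with $|t|>2R$. By (4), (6), (7) and Hölder's inequality, it is $O(2^{-k})$ on $\Omega$. Also $|g_k|\lesssim2^{k/p}$ by (8), which handles $k<d$. Thus $r=g-f-e$ is $O(2^{d/p})$ on $\Omega$.

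Since $|t-t_I|\le2^{-l}$ and $l\le k$, (4) gives
$$|1-A_{J,t}(w)|\lesssim2^{-d}(1+2^k|w-it|),\qquad|A_{J,t}'(w)|\lesssim2^{k-d}.$$
Therefore, on the boundary line,
$$|e_k|+2^{-k}|e_k'|\lesssim2^{-d}Mg_k.$$

Each $A_{J,t}$ is an absolutely convergent Dirichlet series, so $e_k\in H^p$ has frequencies in $[2^{k-2},\infty)$. Hence $\Delta_{k+n}e_k=0$ for $n<-3$. For $n\ge-3$,
$$|\Delta_{k+n}e_k|\lesssim2^{-k-n}M(e_k')\lesssim2^{-n-d}MMg_k.$$
The Littlewood–Paley and Fefferman–Stein inequalities now give
$$\|e\|_{H^p}\lesssim\sum_{n\ge-3}\Big\|\Big(\sum_k|\Delta_{k+n}e_k|^2\Big)^{1/2}\Big\|_{L^p}\lesssim2^{-d}.$$
A sufficiently large $d$ completes the proof. ∎

**Proof of Theorem A(1).** By taking roots we may assume $1<p\le2$. Let $S=(w_j)\in\mathcal I$, and choose $\Omega\supset S$.

First, restrictions of Dirichlet polynomials are dense in $\ell^p_S$. Indeed, suppose $c\in\ell^{p'}_S$ annihilates them. Since $\sum\delta_j<\infty$, the function $\sum c_j\delta_je^{-\xi w_j}$ is entire and of exponential type. It vanishes at every $\xi=\log n$, so Jensen's formula forces it to vanish identically. Thus $c$ annihilates the dense class of Laplace transforms used above. It therefore annihilates $H^p|_S=\ell^p_S$, and $c=0$.

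Now let $\|a\|_{\ell^p_S}\le1$. The Shapiro–Shields theorem and Proposition 1 give $f$ with $\|f\|_p\lesssim1$ such that $a-f|_S$ lies in a fixed ball of $\ell^\infty$. That ball is compact in $\ell^p_S$, because $\sum\delta_j<\infty$. So it has a finite $\frac12$-net consisting of restrictions of Dirichlet polynomials.

Adding one of these polynomials to $f$, we obtain $\|f\|_p\le C(p,S)$ and $\|a-f|_S\|_{\ell^p_S}\le\frac12$. Iteration solves the interpolation problem exactly. ∎

## 4. The obstruction above 2

**Proof of Theorem A(3).** Let $p>2$ and $S\in\mathcal I_p$. By the local embedding theorem [C+], $f(w)/(1+w)\in H^p$ for every $f\in\mathcal H^p$. So $S\in\mathcal I$ by the Shapiro–Shields theorem.

Apply the open mapping theorem to $\{f\in\mathcal H^p:f|_S\in\ell^p_S\}$ with its graph norm. It shows that interpolation is possible with $\|f\|_p\le C_S\|a\|_{\ell^p_S}$.

Take $n$ points of $S$ with $\delta<\delta_j\le2\delta\le1$. For each choice of signs $\epsilon$, choose $f_\epsilon$ with values $\epsilon_j$ at these points and
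$$\|f_\epsilon\|_p\le B:=C_S(2n\delta)^{1/p}.$$
Let $F_j$ be the average of $\epsilon_jf_\epsilon$ over all signs. Then $F_j(w_j)=1$. Bessel's and Jensen's inequalities give
$$\mathbb E\Big(\sum_j|F_j|^2\Big)^{p/2}\le B^p.$$
Since $p>2$, both $\sum\|F_j\|_2^2\le B^2$ and $\sum\|F_j\|_p^p\le B^p$. Hence a single $F=F_j$ satisfies
$$\|F\|_r\le B(2/n)^{1/r}\qquad\text{for both }r=2\text{ and }r=p.$$

Put $\beta=p/2$. For $|\lambda|^2\le\beta$, define $z_q(\lambda)=\lambda q^{-1/2-w_j}$ if $q>p$, and $z_q(\lambda)=q^{-1/2-w_j}$ otherwise. Then $|z_q|^2\le\frac12$ and $\prod(1-|z_q|^2)^{-1}\lesssim\delta^{-|\lambda|^2}$.

The function $h(\lambda)=\mathcal BF(z(\lambda))$ is holomorphic and $h(1)=1$. With $u=\log(1/\delta)$ and $\nu=\log n$, (1) gives
$$\log|h(\lambda)|\le\frac{\nu-u}p+\frac{|\lambda|^2u-\nu}r+O(1),\qquad r=2,p.$$

Fix $0<\tau<1$. Use $r=2$ on the circle $|\lambda|^2=\beta^{\tau-1}$ and $r=p$ on the circle $|\lambda|^2=\beta^\tau$. In Hadamard's three circles theorem at $|\lambda|=1$, these circles have weights $\tau$ and $1-\tau$. Since $\beta^{\tau-1}/2=\beta^\tau/p$, we obtain
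$$0\le(\beta^\tau-1)u-\tau(\beta-1)\nu+O(1).$$
As $\tau\to0$, the ratio $(\beta^\tau-1)/(\tau(\beta-1))$ tends to $\theta_p$. Thus $n\lesssim_{S,\theta}\delta^{-\theta}$ for every $\theta>\theta_p$. Summation over dyadic $\delta$ proves the stated convergence.

Finally, take
$$\delta_j=\frac1{j\log^2(j+1)},\qquad t_j=\delta_1+\dots+\delta_j.$$
This sequence is bounded and separated. It satisfies the Carleson condition because the intervals $(t_j-\delta_j,t_j]$ are disjoint. Since $\sum\delta_j^\theta=\infty$ for all $\theta<1$, it belongs to $\mathcal I$ and to no $\mathcal I_p$ with $p>2$. ∎

## 5. The upper bound in Theorem B

**Proposition 2.** Let $0<p<\infty$. Let $f$ be a Dirichlet polynomial with coefficients in a complex Banach space $X$, involving only primes $q\le x$. Let $\delta\ge0$ and suppose $H:=\min(\log x,1/\delta)\ge3$. Then, with $C$ absolute,
$$\int_0^1\|f(\delta+it)\|_X^p\,dt\le e^{C(\log H)^{1/3}}\,\mathbb E\|\mathcal Bf\|_X^p.$$

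Taking $\delta=0$, or letting $x\to\infty$, gives the two upper bounds in Theorem B.

*Proof.* All constants here are absolute. By (1), composed with linear functionals, we may assume that $L=(\log H)^{1/3}$ is large. Put $r_q=q^{-1/2-\delta}$, so that $\sum_{q\le x}r_q^2\le L^3+O(1)$.

Let $u_q$, $q\le x$, be independent and uniform on $\mathbb T$. Let $D$ be the event that
$$\Big|\sum_{q\le y}r_qu_q\Big|\le2L\quad\text{and}\quad\Big|\sum_{q\le y}r_q^2u_q^2\Big|\le L\qquad\text{for all }y\le x.$$

*Step 1: $\mathbb P(D)\ge e^{-O(L)}$.* Split the primes into $O(L)$ consecutive blocks, each with $\sum r_q^2\le L^2/4$. By Kolmogorov's inequality, with probability at least $\frac34$ all partial sums of $r_qu_q$ within a given block have modulus at most $L$. This event is invariant under rotation of the block.

Suppose the preceding blocks have sum $v$ with $|v|\le L$. With probability at least $\frac14$, the event above occurs and the block sum $v'$ makes an angle at most $\pi/3$ with $-v$. Then
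$$|v+v'|^2\le|v|^2+|v'|^2-|v||v'|\le L^2.$$
So the first condition in $D$ holds with probability at least $4^{-O(L)}$. Since $\sum r_q^4\le1$, the maximal Hoeffding inequality shows that the second fails with probability $O(e^{-cL^2})$. This proves the claim.

*Step 2: a positive kernel.* Put
$$\phi_q(u)=\frac{r_q+u}{1+r_qu},\qquad P_q(\omega)=\frac{1-r_q^2}{|1-r_q\omega|^2}.$$
Conditioned on $D$, the point $\phi(u)=(\phi_q(u_q))$ has density
$$K=\mathbb P(D)^{-1}\mathbf 1_{\phi(D)}\prod_{q\le x}P_q.$$
Put $K_t(\omega)=K((q^{it}\omega_q))$. The function
$$\lambda\mapsto\big\|\mathcal Bf\big((q^{-it}\phi_q(\lambda u_q))_q\big)\big\|_X^{p/2}$$
is subharmonic near the closed unit disc, and $D$ is invariant under $u\mapsto e^{i\vartheta}u$. Therefore
$$\|f(\delta+it)\|_X^{p/2}\le\mathbb E\big[\|\mathcal Bf\|_X^{p/2}K_t\big].\tag{12}$$

*Step 3: overlaps.* We have
$$\log P_q(\phi_q(u))=\log\frac{|1+r_qu|^2}{1-r_q^2}=2r_q\operatorname{Re}u-r_q^2\operatorname{Re}u^2+r_q^2+O(r_q^3).$$
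Hence $\prod_{q\le y}P_q\lesssim e^{5L}\log y$ on $\phi(D)$, for $e\le y\le x$.

Let $h=|t-t'|\in(0,1]$ and $\log y=\min(H,1/h)$. Use the last estimate for the factors $q\le y$ of $K_t$, then drop both indicators and integrate. This gives
$$\mathbb E[K_tK_{t'}]\le e^{O(L)}\log y\prod_{y<q\le x}\big(1+2r_q^2\cos(h\log q)+O(q^{-2})\big).$$
The product is bounded. If $\log y=1/h$, this follows from (3) and Abel summation with the decreasing factor $q^{-2\delta}$. If $\log y=H$, it follows from $\sum_{y<q\le x}r_q^2=O(1)$.

Let $Tg(t)=\mathbb E[gK_t]$, acting from $L^2(\mathbb T^\infty)$ to $L^2[0,1]$. The kernel of $TT^*$ is at most $e^{O(L)}\min(H,|t-t'|^{-1})$. Schur's test gives
$$\|T\|^2\le e^{O(L)}\log H=e^{O(L)}.$$
Apply this to $g=\|\mathcal Bf\|_X^{p/2}$ and use (12). ∎

## 6. The lower bound in Theorem B

Write $F_t(w)=F(w-it)$.

**Lemma 3.** Let $0<p<2$. There is an integer $A=A(p)$ with the following property. For every large $m$, put $k=Am^3$ and $T_m=2^{-k}\mathbb Z\cap[0,1)$. Then there is $F=\mathcal E_b$, with $0\le b_q\le2/p$ and $b_q=0$ for $\log q>2^k$, such that
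$$\mathbb E\Big(\sum_{t\in T_m}|F_t|^2\Big)^{p/2}\le2^{-mp/2}.$$

*Proof.* Put $\ell=Am^2$ and
$$\rho=(2/p)^{1/m},\qquad p_j=p\rho^j,\qquad\eta=\frac{\rho-1}{\rho+1},\qquad a_j=\frac2{p_{j-1}+p_j}.$$
Then $p_0=p$, $p_m=2$, $a_jp_j=1+\eta$ and $(1+\eta)/\rho=1-\eta$. For large $m$ we have $\rho\le2$ and $\eta\asymp1/m$.

For $1\le j\le m$ let $\mathcal P_j=\{q:2^{(j-1)\ell}<\log q\le2^{j\ell}\}$. Set $b_q=2a_j$ on $\mathcal P_j$, and $b_q=0$ elsewhere. On the torus,
$$|F_t|=\exp\sum_ja_jY_j(t),\qquad Y_j(t)=2\sum_{q\in\mathcal P_j}\Big(\frac{\operatorname{Re}(q^{it}\omega_q)}{\sqrt q}-\frac1q\Big).$$
The processes $Y_j$ are independent and stationary.

*Step 1: one block.* Put $Y=Y_j(0)$ and $Y'=Y_j'(0)$. By (5), $\mathbb Ee^Y\lesssim2^{-\ell}$. Let $Q$ be the probability measure with density proportional to $e^Y$.

Under $Q$ the $\omega_q$ are independent, symmetric under conjugation, and have densities bounded below by an absolute constant. So the variables $\operatorname{Im}\omega_q$ are centred, and
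$$\mathbb E_Q|Y'|^2\le4\sum_{q\in\mathcal P_j}\frac{\log^2q}q\lesssim4^{j\ell}.$$
Also, $Y$ is a sum of independent, uniformly bounded variables with total variance $\asymp\ell$. By the Berry–Esseen theorem, $Y$ lies in any given unit interval with $Q$-probability $O(\ell^{-1/2})$. Therefore
$$\mathbb E_Qe^{-2\eta|Y|}\lesssim(\eta^2\ell)^{-1/2}.$$

Let $\psi(y)=e^{y-\eta|y|}$, so that $|\psi'|\le2\psi$ almost everywhere. Say that a dyadic interval $J\subset[0,1)$ has *generation* $j$ if $|J|=2^{-j\ell}$, and in that case put $Y_J=\sup_JY_j$. The fundamental theorem of calculus, stationarity and Cauchy–Schwarz give
$$\mathbb E\psi(Y_J)\le\mathbb Ee^Y\cdot\mathbb E_Q\big[e^{-\eta|Y|}(1+2|J||Y'|)\big]\lesssim2^{-\ell}(\eta^2\ell)^{-1/4}.$$

For $I$ of generation $j-1$, let $W=\sum_J\psi(Y_J)$, summed over its $2^\ell$ children. Since $\eta^2\ell\asymp A$, we can fix $A$ so that $\mathbb EW\le\frac1{16}$. Separating the terms with $Y_J>0$ from the others, we get
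$$\mathbb E\Big(\sum_Je^{(1+\eta)Y_J}\Big)^{1/\rho}\le\mathbb E\big(W+W^{1/\rho}\big)\le\tfrac1{16}+\tfrac14<\tfrac12.\tag{13}$$

*Step 2: iteration.* Set $U_J=1$ in generation $m$. For $I$ of generation $j-1$, define
$$U_I=\Big(\sum_{J\text{ child of }I}\big(e^{a_jY_J}U_J\big)^{p_j}\Big)^{1/p_j}.$$
Every $p_j$ is at most $2$, so $(\sum_{t\in T_m}|F_t|^2)^{1/2}\le U_{[0,1)}$.

In generation $j$, the variable $U_J$ depends only on the blocks after $\mathcal P_j$. By stationarity, $u_j=\|U_J\|_{L^{p_j}}$ does not depend on $J$. Condition on the block $\mathcal P_j$, apply Jensen's inequality, and use (13):
$$u_{j-1}^{p_{j-1}}=\mathbb E\Big(\sum_Je^{(1+\eta)Y_J}U_J^{p_j}\Big)^{1/\rho}\le\tfrac12u_j^{p_{j-1}}.$$
Thus $u_{j-1}\le2^{-1/2}u_j$, and so $u_0\le2^{-m/2}$. ∎

**Proof of the lower bounds.** Fix $0\le\delta\le2^{-k}$, and let $f_m=\sum_{t\in T_m}\epsilon_tF_t$ with independent random signs.

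For each $\tau\in[0,1)$, (4) shows that some $F_t(\delta+i\tau)$ has modulus at least $c=c(p)>0$. Flipping that sign shows that $|f_m(\delta+i\tau)|\ge c$ with probability at least $\frac12$. So, with probability at least $\frac13$, this inequality holds on a set of $\tau$ of measure at least $\frac14$.

By Jensen's inequality and Lemma 3, the mean of $\|f_m\|_p^p$ is at most $2^{-mp/2}$. Markov's inequality therefore gives a choice of signs with
$$\|f_m\|_p^p\le4\cdot2^{-mp/2},\qquad\big|\{\tau\in[0,1]:|f_m(\delta+i\tau)|\ge c\}\big|\ge\tfrac14.\tag{14}$$
Given a small $\delta>0$, take the largest $m$ with $\delta\le2^{-Am^3}$. This proves the second lower bound in Theorem B.

For the first, take $\delta=0$ and truncate. The lift of $F$ is $\gamma\sum_nZ^n/n!$, where $0<\gamma\le1$ and $Z=\sum b_qq^{-1/2}\omega_q$. We have $\|Z\|_2^2\lesssim k$, and the multinomial theorem gives $\|Z^n\|_2^2\le n!\|Z\|_2^{2n}$.

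For large $m$, deleting the terms with $n>k^2$ therefore changes $f_m$ by at most $2^ke^{-k^2/2}$ in $\mathcal H^2$. By (1), applied to the primes with $\log q\le2^k$, the change on $\operatorname{Re}w=0$ is $O(2^{3k/2}e^{-k^2/2})$.

So (14) persists, with different constants, for a polynomial of length at most $N_m=\exp(k^22^k)$. Thus $\Lambda_p(N)\gtrsim2^{mp/2}$ for $N\ge N_m$. Since $\log\log N_m\asymp m^3$, Theorem B follows. ∎

## 7. A non-Blaschke interpolating sequence

**Proof of Theorem A(2).** By taking roots we may assume $1\le p<2$. Keep the notation of Lemma 3. Put $\delta=2^{-k}$ and $v=\delta\widetilde V_{k+2}$. Then $v$ involves only primes with $2^k<\log q<2^{k+4}$. By (6) and (7),
$$v(\delta)\gtrsim1,\qquad|v(w)|\lesssim(1+|w|/\delta)^{-4}+\delta^2\quad(\operatorname{Re}w\ge0,\ |w|\le2).\tag{15}$$

The same estimates with $\xi\chi(\xi)^2$ in place of $\chi(\xi)$ give
$$|\langle v_t,v_{t'}\rangle_{\mathcal H^2}|\lesssim(1+|t-t'|/\delta)^{-4}+\delta^2,\qquad t,t'\in T_m.$$
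By Schur's test, $\|\sum_{T_m}c_tv_t\|_2^2\lesssim\sum|c_t|^2$.

Let $\Phi$ be either the function $F$ of Lemma 3, or $\mathcal E_b$ with $b=\frac2p\mathbf 1_{\log q\le2^k}$. Conditioning on the primes in $\Phi$ gives
$$\Big\|\sum c_t\Phi_tv_t\Big\|_p^p\lesssim\mathbb E\Big(\sum|c_t\Phi_t|^2\Big)^{p/2}.\tag{16}$$

Fix a large integer $\kappa$, and consider the row
$$S_m=\{\delta+it:\ t\in\kappa\delta\mathbb Z\cap[0,1)\}.$$
By (4) and (15), the matrix $\big((\Phi v)(\delta+i(t'-t))\big)$ indexed by this row has diagonal $\gtrsim1$. Its off-diagonal row and column sums are $O(\kappa^{-4}+\delta)$. For large $\kappa$ and $m$, its inverse is therefore uniformly bounded on every $\ell^r$, $1\le r\le\infty$.

By (16), (5) and Lemma 3, any data $a$ on $S_m$ have two interpolants $f'$ and $f''$ of the form in (16), with
$$\|f'\|_p^p\lesssim\delta\sum|a_t|^p,\qquad\|f''\|_p\lesssim2^{-m/2}\max|a_t|.$$
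Both are bounded in the half-plane by $C_m\max|a_t|$. At any fixed point $w$ of an earlier row, (15) shows that both are $O_w(\delta^2\sum|a_t|)$.

We take $S=\bigcup_nS_{m_n}$, choosing $m_1<m_2<\cdots$ inductively. Given $\|a\|_{\ell^p_S}\le1$, let $f_n'$ interpolate $a$ on the $n$th row. Let $f_n''$ interpolate $-\sum_{i<n}(f_i'+f_i'')$ on that row.

The data for $f_n''$ are bounded by a constant depending only on $m_1,\dots,m_{n-1}$. So we can choose $m_n$, independently of $a$, so large that:

- $\|f_n''\|_p\le2^{-n}$;
- the restriction of $f_n'+f_n''$ to the earlier rows has $\ell^p_S$ norm at most $2^{-n-1}$.

The $f_n'$ are martingale differences. Since $1\le p\le2$, we have $\|\sum f_n'\|_p^p\lesssim\sum\|f_n'\|_p^p\lesssim1$. Hence $f=\sum(f_n'+f_n'')$ converges in $\mathcal H^p$, with $\|f\|_p\lesssim1$ and $\|f|_S-a\|_{\ell^p_S}\le\frac12$.

Iteration shows that $S\in\mathcal I_p$. Each row contributes at least $1/\kappa$ to $\sum\delta_j$, so this sum diverges. ∎

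## 8. Proof of Corollary C

The bound for the logarithmic means follows from Theorem B, vertical translation and concavity of the logarithm.

For the zeros, let $\Omega_r=\{\operatorname{Re}w>0,\ |w|<r\}$, and choose $w_0\in\Omega_r$ with $f(w_0)\ne0$. Let $\mathcal G$ and $\mu$ be the Green function and harmonic measure of $\Omega_r$ at $w_0$, with $\mathcal G=0$ outside $\Omega_r$. For small $\delta$, Jensen's formula reads
$$\mathcal J_\delta(f):=\sum_{f(z)=0}\mathcal G(z-\delta)=\int\log|f(\delta+w)|\,d\mu(w)-\log|f(\delta+w_0)|.\tag{17}$$

The measure $\mu$ has bounded density. By (1), the integral of $\log^+|f(\delta+w)|$ over the circular arc is bounded uniformly in $\delta$. Over the diameter it is $O((\log\frac1\delta)^{1/3})$. Take $r=2R$. Since $\mathcal G(w)\gtrsim\operatorname{Re}w$ on $\Omega_R$, (17) gives the required bound for the zeros with $\operatorname{Re}z>2\delta$.

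For sharpness, take $r=2$ and $w_0=1$. The density of $\mu$ is bounded below on the segment $[0,i]$. Work in the Baire space $\{f\in\mathcal H^p:f(1)\ne0\}$. For a small constant $c'>0$, put
$$\mathcal O_n=\big\{f:\ \mathcal J_\delta(f)>c'(\log\tfrac1\delta)^{1/3}\text{ for some }0<\delta<1/n\big\}.$$
By Hurwitz's theorem, $\mathcal J_\delta$ is lower semicontinuous, so $\mathcal O_n$ is open.

To see that it is dense, fix a Dirichlet polynomial $P$ with $P(1)\ne0$ and a small $\varepsilon>0$. Take $f_m$ from (14) with $\delta=2^{-Am^3}$, and put
$$g_\vartheta=P+2^{m/4}f_m+\varepsilon e^{i\vartheta}.$$
Then $\|g_\vartheta-P\|_p\lesssim\varepsilon+2^{-m/4}$. The mean of $\log|g_\vartheta|$ over $\vartheta$ equals $\log\max(|P+2^{m/4}f_m|,\varepsilon)$. By (14) and (17), some $\vartheta$ therefore satisfies
$$\mathcal J_\delta(g_\vartheta)\ge c''m-O_{P,\varepsilon}(1),$$
where $c''>0$ is absolute. If $c'$ is small enough in terms of $A$, then $g_\vartheta\in\mathcal O_n$ for large $m$.

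By Baire's theorem there is $f\in\bigcap_n\mathcal O_n$. Its zeros stay away from $w_0$, so $\mathcal G(z-\delta)\lesssim\operatorname{Re}z$ for small $\delta$. Thus the sum over zeros in Corollary C is not $o((\log\frac1\delta)^{1/3})$. By (17), neither is the logarithmic mean. ∎

## References

- [AM] V. Allu, D. K. Mondal, *Local Nevanlinna embedding for Hardy space of Dirichlet series below critical exponent*, arXiv:2610.25002.
- [BB] F. Bayart, O. F. Brevig, *Composition operators and embedding theorems for some function spaces of Dirichlet series*, Math. Z. 293 (2019).
- [BBSS] A. Bondarenko, O. F. Brevig, E. Saksman, K. Seip, *Linear space properties of $H^p$ spaces of Dirichlet series*, arXiv:1801.06515.
- [C+] B. Chen, X. Fang, F. Guo, S. Hou, Y. Shao, Q. Zhou, *The local embedding problem for Hardy spaces of Dirichlet series*, arXiv:2609.11560.
- [CG] B. Cole, T. Gamelin, *Representing measures and Hardy spaces for the infinite polydisk algebra*, Proc. London Math. Soc. 53 (1986).
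- [DP] A. Defant, A. Pérez, *Hardy spaces of vector-valued Dirichlet series*, arXiv preprint, March 2016.
- [FZ] M. Fang, O. Zeitouni, *Slowdown for time inhomogeneous branching Brownian motion*, J. Stat. Phys. 149 (2012).
- [H] A. J. Harper, *Moments of random multiplicative functions, I*, Forum Math. Pi 8 (2020).
- [HLS] H. Hedenmalm, P. Lindqvist, K. Seip, *A Hilbert space of Dirichlet series and systems of dilated functions in $L^2(0,1)$*, Duke Math. J. 86 (1997).
- [OSa] J.-F. Olsen, E. Saksman, *On the boundary behaviour of the Hardy spaces of Dirichlet series and a frame bound estimate*, arXiv:0907.2708.
- [OSe] J.-F. Olsen, K. Seip, *Local interpolation in Hilbert spaces of Dirichlet series*, arXiv:math/0608506.
- [P] K.-M. Perfekt, *A Fejér–Riesz inequality for Dirichlet series*, arXiv:2609.03855.
- [SS] E. Saksman, K. Seip, *Some open questions in analysis for Dirichlet series*, arXiv:1601.01616.
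- [ShS] H. S. Shapiro, A. L. Shields, *On some interpolation problems for analytic functions*, Amer. J. Math. 83 (1961).
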